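\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[text={15.4cm,22cm},centering]{geometry}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent\emph{Proof.} }{\hfill$\Box$\medskip}

\newcommand{\mA}{\mathfrak{A}}
\newcommand{\mB}{\mathfrak{B}}
\newcommand{\mC}{\mathfrak{C}}
\newcommand{\mD}{\mathfrak{D}}
\newcommand{\mX}{\mathfrak{X}}
\newcommand{\mY}{\mathfrak{Y}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CSP}{\mathsf{CSP}}
\newcommand{\PTIME}{\mathrm{PTIME}}
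\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sd}{\le_{\mathrm{sd}}}
\newcommand{\LT}[1]{C^{#1}_{\infty\omega}(\mathbf{Tay})}

\title{Quantifiers for all tractable constraint satisfaction problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend infinitary counting logic by vectorized Lindstr\"om quantifiers for
all finite templates on the tractable side of the constraint satisfaction (CSP)
dichotomy. One formula may use infinitely many templates, of unbounded size. We
show that for every $k$ there are two non-isomorphic structures that no
$k$-variable sentence of this logic distinguishes. This gives a dichotomy that
needs no complexity assumption: a CSP is definable in the logic if, and only if,
its template has a weak near-unanimity polymorphism. The logic also misses a
polynomial-time property, although it can solve tractable CSP whose template is
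part of the input. The main tool is a local-to-global theorem for finite Taylor
algebras in which the level of consistency does not depend on the algebra.
\end{abstract}

\section{Introduction}

A Lindstr\"om quantifier turns a decision problem into a logical operator. An
inexpressibility theorem for a logic with the quantifier for a class $\cK$
therefore says that some problem cannot be solved in that logic with an oracle
for $\cK$. To reflect the reductions used in complexity theory, the quantifier
has to be \emph{vectorized}, that is, applicable to structures whose elements
are tuples. Hella's arity hierarchy~\cite{Hella96} gives no lower bounds for
such logics. The best studied family for which lower bounds survive
vectorization is that of the linear-algebraic quantifiers~\cite{DGP19,Lic23,DGL23}.

Constraint satisfaction problems supply another natural family. For a finite
structure $\mC$, the \emph{template}, let $\CSP(\mC)$ be the class of finite
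structures with a homomorphism to $\mC$. Bulatov~\cite{Bul17} and
Zhuk~\cite{Zhuk20} proved that $\CSP(\mC)$ is in $\PTIME$ if $\mC$ has a weak
near-unanimity polymorphism. It is NP-complete otherwise. We call templates of
the first kind \emph{Taylor templates}. They include Horn and
2-satisfiability, linear equations over any finite ring, and coset constraints
over any finite group. Counting logic alone cannot solve linear
equations~\cite{ABD09}, and it is natural to ask how much it gains from oracles
for all of these problems.

Hella~\cite{Hella23} proved lower bounds for CSP quantifiers whose templates have
bounded size. Dawar and Hella~\cite{DH24} removed the size bound and grouped
quantifiers by the identities that polymorphisms satisfy. They obtained a lower
bound for quantifiers closed under a partial near-unanimity operation, and they
singled out the Maltsev case as the next challenge. The obstacle they identified
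is that structures in the style of Cai, F\"urer and Immerman~\cite{CFI92} encode
linear equations over some finite ring, and are thus separated by a Maltsev
template. Dawar, Hella and Pago~\cite{DHP25} later proved arity hierarchies, and
a Maltsev lower bound for a fixed number of variables. The quantifiers in these
papers are not vectorized. Indeed, closure under partial polymorphisms is too
weak a restriction to survive vectorization (Remark~\ref{rem:partial}).

The present paper treats all Taylor templates at once, with vectorization. We
write $\LT{k}$ for the $k$-variable infinitary counting logic with all the
corresponding quantifiers. Our main result, Theorem~\ref{thm:main}, gives for
every $k$ two non-isomorphic structures that agree on all sentences of $\LT{k}$.
The order of choices is essential here. The two structures are fixed first, and
the templates may depend on them and be far larger than they are.

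We draw two consequences. First, $\CSP(\mC)$ is definable in $\LT{\omega}$ if,
and only if, $\mC$ is a Taylor template (Theorem~\ref{thm:dichotomy}). Thus the
tractable CSP, all taken together, do not define a single problem on the hard
side of the dichotomy. Second, some polynomial-time property is not definable in
$\LT{\omega}$ (Theorem~\ref{thm:ptime}). Because the size of the templates is
unrestricted, this applies also to \emph{uniform} CSP quantifiers, for which the
template and a Maltsev or Siggers polymorphism are part of the input
(Corollary~\ref{cor:fpc}).

The proof has an algebraic half and a combinatorial half. In
Sections~\ref{sec:reach} and~\ref{sec:local} we show that a suitably consistent
instance over a Taylor algebra has a solution if each of its local solutions lies
in two symmetric families of local solutions, one indexed by a $2$-group and one
by a $3$-group. We combine the absorption theory of Barto and Kozik~\cite{BK12}
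and Zhuk's chains of strong subalgebras~\cite{Zhuk20,Zhuk24} with the minimal
sets of Hobby and McKenzie~\cite{HM88}. These confine any obstruction to a single
prime, which is then removed by averaging over a group of coprime order. In
Section~\ref{sec:fool} we construct structures that provide the two families.
They encode a determinant that cannot be read off from a few elements.

Coprime averaging was used against rank logic by Gr\"adel and
Pakusa~\cite{GP19}. The idea of playing the primes $2$ and $3$ against each other
is due to Berkholz and Grohe~\cite{BG17}, and was developed for CSP by Lichter
and Pago~\cite{LP25}. The closest earlier result is that of
Gkantzounis~\cite{Gka26}, who showed that the cohomological equivalence of
\'O~Conghaile~\cite{OC22} does not decide isomorphism. He hides the sign of a
permutation behind linear equations, and finds local distributions whose
denominators are powers of $2$ and of $3$. Our structures follow the same plan,
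with a determinant in place of the sign. Those three papers concern linear
relaxations over the integers. The principal new step here is the passage from
such relaxations to arbitrary Taylor algebras.

\section{Preliminaries}\label{sec:prelim}

All structures and algebras are finite and non-empty. Vocabularies are finite and
relational, with positive arities. We write $\mA\to\mB$ if there is a
homomorphism from $\mA$ to $\mB$, and $[n]$ for $\{1,\dots,n\}$.

\subsection{Generalized quantifiers}

An \emph{$m$-dimensional interpretation} $\cI$ of a vocabulary $\tau$ consists of
a formula $\psi_R$ for each $R\in\tau$, with a designated list of
$m\cdot\mathrm{ar}(R)$ distinct variables. The other free variables are
\emph{parameters}. Given a structure $\mA$ and values $\vec a$ for the
parameters, these formulas define a $\tau$-structure $\cI(\mA,\vec a)$ with
universe $A^m$. For a class $\cK$ of $\tau$-structures, the formula $Q_\cK\,\cI$
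holds of $\vec a$ in $\mA$ if $\cI(\mA,\vec a)\in\cK$.

A \emph{polymorphism} of $\mC$ is a homomorphism $\mC^I\to\mC$, where $I$ is a
non-empty finite set. We call $\mC$ a \emph{Taylor template} if it has a
polymorphism $w$ of arity at least $3$ with
$w(y,x,\dots,x)=w(x,y,x,\dots,x)=\dots=w(x,\dots,x,y)$. It is equivalent to ask
for a \emph{Siggers} polymorphism, one with $s(x,y,z,x)=s(y,x,y,z)$. A
\emph{Maltsev} polymorphism, one with $d(x,x,y)=d(y,x,x)=y$, is sufficient. See
\cite{BKW17} for these facts.

\begin{definition}
The logic $\LT{k}$ consists of the formulas in the variables $x_1,\dots,x_k$ that
are built from atomic formulas by negation, infinitary conjunction, counting
quantifiers $\exists^{\ge j}\vec y$ over tuples, and quantifiers
$Q_{\CSP(\mC)}\,\cI$. Here $\mC$ is any Taylor template and $\cI$ may have any
dimension. The union of these logics is $\LT{\omega}$.
\end{definition}

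The logic $\LT{\omega}$ is closed under interpretations. Substituting an
$m$-dimensional interpretation with $c$ variables into a $k$-variable formula
gives a formula with at most $mk+c$ variables. This remains so if the
interpretation restricts the universe to a definable set, because elements that
occur in no tuple do not affect membership in $\CSP(\mC)$.

For a vocabulary $\tau$, the \emph{uniform Siggers CSP} is the class of
structures that consist of a $\tau$-structure $\mX$, a $\tau$-structure $\mC$ on
a subset named by a unary predicate, and the graph of a Siggers polymorphism of
$\mC$, such that $\mX\to\mC$. The \emph{uniform Maltsev CSP} is defined in the
same way. The latter is in $\PTIME$~\cite{BD06}.

\begin{proposition}\label{prop:uniform}
The uniform Siggers and Maltsev CSP are definable in $\LT{\omega}$.
\end{proposition}

\begin{proof}
The condition on the operation is first-order. When it holds, $\mC$ is a Taylor
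template. Hence $\mX\to\mC$ if, and only if, $\mC\to\mD$ implies $\mX\to\mD$ for
every Taylor template $\mD$. This is an infinitary conjunction of formulas with a
bounded number of variables.
\end{proof}

\begin{remark}\label{rem:partial}
The quantifiers of~\cite{DH24} are given by classes that are preserved by
deleting tuples, and by adding the tuples that a partial near-unanimity or
Maltsev operation produces componentwise. Their vectorizations define every class
$\cK$ of graphs. Encode a graph $(V,E)$ on the universe $V^2$ by putting
$((u,u),(v,v),(u,v))$ in one of two ternary relations, according to whether
$(u,v)\in E$. The last entry of a tuple determines it, so neither partial
operation produces a new tuple. The structures obtained from encodings of members
of $\cK$ by deleting tuples thus form a closed class. It contains the encoding of
a graph only if that graph is in $\cK$.
\end{remark}

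\subsection{Taylor algebras}\label{sec:taylor}

We use the same letter for an algebra and its universe. Subalgebras are
non-empty, and simple algebras have at least two elements. We write
$P\sd\prod_i D_i$ if $P$ is a subalgebra that projects onto every factor. A
binary relation is \emph{linked} if it is connected as a bipartite graph. A
\emph{polynomial} is a term operation with constants substituted for some of its
variables. A subalgebra $C$ of $B$ is \emph{$3$-absorbing} if some ternary term
takes a value in $C$ whenever two of its arguments are in $C$.

Let $\mC$ be a Taylor template. We may replace it by its core without changing
$\CSP(\mC)$. Its idempotent polymorphisms then form a Taylor algebra, which has a
minimal Taylor reduct $\bT$. Every member of the class $\cV$ of finite algebras
in the variety generated by $\bT$ is again minimal
Taylor~\cite[Propositions~5.2 and~5.4]{BBBKZ24}. In particular these algebras are
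idempotent, and the relations of $\mC$ are subalgebras of powers of $\bT$, or
empty. We need three more facts. Let $B\in\cV$.
\begin{itemize}
\item[(A1)] If $B$ has no proper $3$-absorbing subalgebra, then the only linked
$R\sd B^2$ is $B^2$. This is Zhuk's refinement of the absorption theorem; see
\cite[Section~4]{BBBKZ24}.
\item[(A2)] If $C$ is a $3$-absorbing subalgebra of $B$, then
$(C\times B)\cup(B\times C)$ is a subalgebra of $B^2$
\cite[Theorem~5.9]{BBBKZ24}.
\item[(A3)] $\bT$ has a term $c$ of some odd arity $2j+1\ge3$ that is invariant
under cyclic shifts of its arguments~\cite{BK12}.
\end{itemize}
Put $t(x,y,z)=c(x,\dots,x,y,\dots,y,z)$, with $j$ copies each of $x$ and $y$.
This one term witnesses all $3$-absorption in $\cV$. For if two arguments of $t$
are in a $3$-absorbing $C$, then $j+1$ cyclically consecutive arguments of $c$
are in $C$. Some cyclic shift has entries from $C$ in all the other positions,
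and (A2) puts the common value of $c$ on the two tuples in $C$.

From now on \emph{absorbing} means $3$-absorbing with respect to $t$. Absorption
is preserved by images and preimages under surjective homomorphisms, and by
non-empty intersections with subalgebras. An algebra is \emph{absorption-free} if
it has no proper absorbing subalgebra.

\begin{lemma}\label{lem:abs}
(a) Homomorphic images and finite products of absorption-free algebras in $\cV$
are absorption-free.

(b) Let $B,S\in\cV$ be absorption-free, with $S$ simple. Every $R\sd B\times S$
is either $B\times S$ or the graph of a homomorphism $B\to S$.
\end{lemma}

\begin{proof}
(a) The claim for images follows by taking preimages. An absorbing subalgebra of
a product of two absorption-free algebras projects onto the first factor. By
idempotence each of its fibres absorbs the second factor, and so equals it.

(b) Relate two elements of $S$ if they have a common $R$-neighbour. The
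transitive closure of this relation is a congruence. If it is equality, $R$ is
the graph of a function. Otherwise $R$ is linked. Then
$\{((b,s),(b',s'))\mid (b,s'),(b',s)\in R\}$ is a linked subdirect subalgebra of
$(B\times S)^2$. By (a) and (A1) it is the full relation, and so $R$ is full.
\end{proof}

\subsection{Minimal sets}

Let $Q$ be an algebra in a Taylor variety, and let $\delta\prec\delta'$ be a
covering pair of its congruences. A \emph{minimal set} is an inclusion-minimal
set of the form $f(Q)$, where $f$ is a unary polynomial that does not map
$\delta'$ into $\delta$. A \emph{trace} of a minimal set $N$ is a class of
$\delta'|_N$ that contains more than one class of $\delta|_N$. We use the
following results of Hobby and McKenzie
\cite[Theorems~2.8, 2.11, 2.13 and~9.6, Lemmas~4.15 and~4.20]{HM88}.
\begin{itemize}
\item[(M1)] $N$ is the image of a polynomial $e$ with $e\circ e=e$. For each
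$(a,b)\in\delta'\setminus\delta$ there is a polynomial $f$ with $f(Q)=N$ and
$(f(a),f(b))\notin\delta$. A unary polynomial that maps $N$ into $N$ either
permutes $N$ or maps $\delta'|_N$ into $\delta$.
\item[(M2)] One of the following holds.
\begin{itemize}
\item[(i)] There is just one trace. It is the union of two classes of
$\delta|_N$, one of which is a singleton $\{1\}$. A binary polynomial $\wedge$
preserves $N$ and satisfies $u\wedge1=1\wedge u=u\wedge u=u$ for $u\in N$.
\item[(ii)] A ternary polynomial $d$ preserves $N$ and each trace $M$, and is a
Maltsev operation on $M$. The set $M/\delta$ has the structure of a vector space
over a finite field, on which every such polynomial induces $u-v+w$.
\end{itemize}
\end{itemize}
Alternative (i) covers types $\mathbf3$, $\mathbf4$ and $\mathbf5$, and (ii) is
type $\mathbf2$. Type $\mathbf1$ does not occur in a Taylor variety.

\section{Reachable elements}\label{sec:reach}

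Fix $\bT$ and $\cV$ as above. We single out elements near which every relation
behaves as it would in a Maltsev algebra. The chains defined below are a form of
Zhuk's chains of strong subalgebras, and Proposition~\ref{prop:rect} is a variant
of his results on the parallelogram property~\cite{Zhuk20,Zhuk24}. See also
Brady's stable subalgebras~\cite{Bra22}. We give full proofs in the form we need.

\begin{definition}
Let $C$ be a proper subalgebra of $B\in\cV$. The passage from $B$ to $C$ is an
\emph{absorbing step} if $C$ absorbs $B$. It is a \emph{quotient step} if $B$ is
absorption-free and $C=h^{-1}(s)$, where $h$ is a homomorphism of $B$ onto a
simple algebra $S$ and $s\in S$. A \emph{chain} in $D$ is a sequence of steps
starting from $D$. An element $a\in D$ is \emph{reachable} if some chain in $D$
ends in $\{a\}$.
\end{definition}

The algebra $S$ in a quotient step is absorption-free by Lemma~\ref{lem:abs}(a).

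\begin{lemma}\label{lem:image}
Every algebra in $\cV$ has a reachable element. Surjective homomorphisms map
reachable elements to reachable elements.
\end{lemma}

\begin{proof}
A step is possible from every algebra with two or more elements, which proves the
first claim. Let $g$ be a homomorphism, and consider a step from $B$ to $C$. If
the step is absorbing, $g(C)$ absorbs $g(B)$. If it is a quotient step given by
$h\colon B\to S$, then $g(B)$ is absorption-free, and Lemma~\ref{lem:abs}(b)
applies to $\{(g(b),h(b))\mid b\in B\}$. In either case $g(C)=g(B)$, or the
passage from $g(B)$ to $g(C)$ is a step.
\end{proof}

Suppose that $P\sd\prod_{i\in I}D_i$ and that a chain is fixed in each $D_i$. A
\emph{box} is a product $\prod_iB_i$ in which each $B_i$ is a member of the $i$th
chain. To \emph{widen} a box at $i$ is to replace $B_i$ by its predecessor in the
chain. For a map $h$ defined on $B_j$, the \emph{$h$-image} of the box is
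$\{h(u_j)\mid u\in P\cap\prod_iB_i\}$.

\begin{lemma}\label{lem:allone}
Let $h$ be a homomorphism of $B_j$ onto a simple absorption-free algebra $S$. The
$h$-image of the box $\prod_iB_i$ is $S$, or has at most one element.
\end{lemma}

\begin{proof}
We use induction on the total number of steps leading to the $B_i$. If $B_i=D_i$
for all $i\ne j$, the image is $S$ because $P$ is subdirect. Otherwise widen the
box at some $i\ne j$, and let $P'$ be the intersection of $P$ with the wider box.
By induction we may assume that the $h$-image of the wider box is $S$.

If the step at $i$ is absorbing, the $h$-image of the original box is empty or
absorbs $S$, and we are done. Suppose it is a quotient step, given by a map $h'$
onto $S'$. By induction the image of $P'$ in $S'$ is a single element or all of
$S'$. In the first case the step removes all of $P'$ or none of it. In the second
case the image of $P'$ in $S'\times S$ is subdirect. By Lemma~\ref{lem:abs}(b),
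its fibre over a point of $S'$ is $S$ or a single element.
\end{proof}

A \emph{fibre of $P$ at $i$} is the set of values of coordinate $i$ that complete
a given assignment of the other coordinates to a tuple of $P$. Let $\Theta_i(P)$
be the set of pairs that lie in a common fibre at $i$. It is a reflexive and
symmetric subalgebra of $D_i^2$, so its transitive closure is a congruence.

\begin{lemma}\label{lem:fork}
Let $B$ be a member of a chain in $D_i$, and let $h$ be a homomorphism of $B$
onto a simple absorption-free algebra $S$. Let $F$ be the fibre of $P$ at $i$
over a tuple $\vec w$ of reachable elements. If $\emptyset\ne h(F\cap B)\ne S$,
then $h(u)=h(v)$ for all $u,v\in B$ with $(u,v)\in\Theta_i(P)$.
\end{lemma}

\begin{proof}
Write coordinate $i$ first, and consider the subdirect relation
\[
Z=\{(u,v,\vec z)\mid (u,\vec z)\in P,\ (v,\vec z)\in P\}.
\]
Restrict $u$ and $v$ to $B$. Restrict the entries of $\vec z$ one step at a time
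along chains that end in the entries of $\vec w$. At each stage let $Y$ be the
set of pairs $(h(u),h(v))$ that arise from the remaining tuples. It is never
empty, since $F\cap B\ne\emptyset$. At the start $Y$ contains the diagonal of
$S$. If the lemma fails, it contains another pair too, and so $Y=S^2$ by
Lemma~\ref{lem:abs}(b). We show that $Y=S^2$ persists. This is a contradiction,
since at the end $Y=h(F\cap B)^2$.

An absorbing step preserves $Y=S^2$ because $S^2$ is absorption-free. Consider a
quotient step, given by a map onto $S'$. By Lemma~\ref{lem:allone} for $Z$, the
image in $S'$ of the tuples present before the step is a single element or all of
$S'$. In the first case the step changes nothing. In the second, their image in
$S^2\times S'$ is subdirect. If it is the full product, $Y=S^2$ after the step.
If not, it is the graph of a map $\phi$ from $S^2$ onto $S'$. But whenever
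$(u,v,\vec z)$ is present, so are $(u,u,\vec z)$ and $(v,v,\vec z)$. Thus
$\phi(s,s)=\phi(s,s')=\phi(s',s')$ for all $s,s'\in S$. This makes $\phi$
constant, which is impossible.
\end{proof}

\begin{proposition}\label{prop:rect}
Let $|I|\ge3$, and let $r\in\prod_{i\in I}D_i$ have reachable entries. Let
$P\sd\prod_iD_i$ be maximal among the subalgebras that do not contain $r$.
Suppose that for each $i$ some tuple of $P$ agrees with $r$ outside $i$. Then for
each $i$ there is a congruence $\sigma_i$ of $D_i$ such that every non-empty
fibre of $P$ at $i$ is a class of $\sigma_i$.
\end{proposition}

\begin{proof}
Fix chains that end in the entries of $r$, and fix a coordinate $x$. The fibre
$F$ at $x$ over the other entries of $r$ is non-empty and omits $r_x$. So the
chain in $D_x$ has a step from $B$ to $C$ such that $F$ meets $B$ but not $C$.

We claim that this is a quotient step. Choose two further coordinates $y$ and
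$z$. Start from the box with $C$ at $x$ and $\{r_i\}$ at each $i\neq x$. It
misses $P$. Widen it at $y$ for as long as it misses $P$, and then do the same at
$z$. By the hypothesis on $r$, this stops before $D_y$ or $D_z$ is reached. We
obtain a box $\mathcal B$ that misses $P$, but meets $P$ when widened at any one
of $x,y,z$.

The three steps in question are of the same kind. Suppose instead that the step
at $i$ is absorbing, while the step at $j$ is a quotient step to $h^{-1}(s)$,
with $h$ mapping onto $S$. Widen $\mathcal B$ at both places. The $h$-image now
contains $s$ and another element, so it is $S$ by Lemma~\ref{lem:allone}. The
$h$-image of $\mathcal B$ widened only at $j$ is non-empty and absorbs $S$. It
therefore contains $s$, and so $\mathcal B$ meets $P$, a contradiction. Nor are
all three steps absorbing. If they were, applying $t$ to tuples of $P$ from the
three widened boxes would give a tuple of $P$ in $\mathcal B$. This proves the
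claim.

Let $h\colon B\to S$ define the step to $C$. By Lemma~\ref{lem:fork}, the
relation $\Theta=\Theta_x(P)$ relates two elements of $B$ only if $h$ agrees on
them. Now apply that lemma to $\Theta\sd D_x^2$ in place of $P$, with
$\vec w=r_x$. The relevant fibre meets $B$ in a set whose image is $\{h(r_x)\}$,
so $\Theta\circ\Theta$ has the same property as $\Theta$. Repeating this, we find
that the transitive closure $\sigma_x$ of $\Theta$ has the property too.

Hence $r_x$ is not $\sigma_x$-related to the elements of $F\cap B$. As $F$ lies
in one class of $\sigma_x$, it is related to no element of $F$. Replacing each
non-empty fibre at $x$ by the $\sigma_x$-class containing it thus gives a
subalgebra that still omits $r$. By maximality this subalgebra is $P$.
\end{proof}

\section{Symmetric families of local solutions}\label{sec:local}

An \emph{instance} over $\bT$ consists of a finite set of variables and a finite
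set of constraints $(W,R)$, where $W$ is a set of variables and $R$ is a
subalgebra of $\bT^W$. A \emph{solution} is an assignment whose restriction to
$W$ lies in $R$ for every constraint. We write $v$ for the set $\{v\}$ in
subscripts.

\begin{definition}
A \emph{$k$-strategy} for an instance consists of non-empty sets
$G_W\subseteq\bT^W$, one for each set $W$ of at most $k$ variables. We require
that restriction maps $G_W$ onto $G_{W'}$ whenever $W'\subseteq W$, and that
$G_W\subseteq R$ for every constraint $(W,R)$. Let $D_v$ be the subalgebra of
$\bT$ generated by $G_v$. The strategy is \emph{reachable} if, for every variable
$v$, every element of $G_v$ is reachable in $D_v$.
\end{definition}

\begin{definition}\label{def:family}
Let $\ell$ be a prime and let $r\in G_U$. An \emph{$\ell$-symmetric family
through $r$} consists of a finite abelian $\ell$-group $H$ and maps
$\alpha_W\colon H\to G_W$, for $|W|\le k$, such that
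\begin{itemize}
\item $\alpha_U$ is constant with value $r$, and
\item for every $v\in W$ there is $s\in H$ with $\alpha_W(h)(v)=\alpha_v(h+s)$
for all $h\in H$.
\end{itemize}
\end{definition}

The shifts $s$ need not fit together, so the maps $\alpha_W$ need not come from
global assignments. The shifts disappear, however, under any operation that is
invariant under translation by $H$. We first find such operations on traces. The
next lemma reflects the known structure of minimal sets of type
$\mathbf2$~\cite[Chapters~4 and~13]{HM88}.

\begin{lemma}\label{lem:average}
Let $M$ be a trace of $Q$ as in (M2)(ii), and let $p$ be the characteristic of
$M/\delta$. Let $H$ be a finite abelian group of order prime to $p$. There is a
polynomial $\mathrm{av}$ of $Q$, with arguments indexed by $H$, which is
idempotent on $M$ and satisfies
$\mathrm{av}((\phi(h))_{h\in H})=\mathrm{av}((\phi(h+s))_{h\in H})$ for all
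$\phi\colon H\to M$ and $s\in H$.
\end{lemma}

\begin{proof}
Consider the Maltsev algebra $(M,d)$. Reading $d$ as $u-v+w$ assigns an integer
coefficient to each variable of a term, and every list of integers with sum $1$
arises in this way. A unary polynomial $g$ of $(M,d)$ acts on $M/\delta$ as
$u\mapsto\kappa u+b$, where $\kappa$ is the coefficient of its variable. By (M1),
\begin{equation}\label{eq:perm}
\text{if $p\nmid\kappa$, then $g$ permutes $M$.}
\end{equation}
Suppose $g\circ g=g$ and $g$ is not the identity. Then $p\mid\kappa$, so for
fixed $a\in M$ the polynomial $d(u,g(u),a)$ is a permutation. It is constant on
the image of $g$, so $g$ is constant. By (M1), it follows that $M$ itself is the
minimal set for every covering pair $\beta\prec\beta'$ of congruences of $(M,d)$.

Alternative (i) cannot hold for such a pair. Indeed, for $o\ne1$ the polynomials
$u\wedge1$ and $u\wedge o$ have the same coefficient. The first is the identity,
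and the second sends both $1$ and $o$ to $o$, contrary to~\eqref{eq:perm}. So
each class of $\beta'$ is, modulo $\beta$, either a point or a vector space on
which $d$ induces $u-v+w$. The characteristic $p'$ of this space is $p$.
Otherwise take a binary term with coefficients $p'$ and $1-p'$, and put a
constant from the class in its second place. The resulting polynomial collapses
the space, again contrary to~\eqref{eq:perm}.

Choose a term $w$ of $(M,d)$, with variables indexed by $H$, all of whose
coefficients are congruent to $|H|^{-1}$ modulo $p$. For $\phi\colon H\to M$
define
\[
(\Phi\phi)(h)=w\bigl((\phi(h+h'))_{h'\in H}\bigr).
\]
The operator $\Phi$ commutes with translations. If $\phi$ takes its values in one
class of $\beta'$, then $\Phi\phi$ takes its values in one class of $\beta$,
namely the mean of the values of $\phi$. So if $j$ is the length of a maximal
chain of congruences of $(M,d)$, then $\Phi^j\phi$ is constant for every $\phi$.
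We take $\mathrm{av}(\phi)=(\Phi^j\phi)(0)$.
\end{proof}

The following lemma is the heart of the proof. Its first case is related to the
quasi-$2$-decomposability used by Bulatov~\cite{Bul17}.

\begin{lemma}\label{lem:key}
Suppose an instance has a reachable $k$-strategy with a $2$-symmetric and a
$3$-symmetric family through each of its members. Let $Q\le\prod_vD_v$ be the set
of solutions with values in the $D_v$. If every member of every $G_W$ with
$|W|\le2$ extends to an element of $Q$, then every member of the strategy does.
\end{lemma}

\begin{proof}
Suppose $r\in G_U$ does not extend, with $U$ minimal. Then $|U|\ge3$, and for
each $i\in U$ there is $q^i\in Q$ that agrees with $r$ on $U\setminus\{i\}$.
Since $G_v$ generates $D_v$, the algebra $Q$ is subdirect. Enlarge its projection
on $U$ to a subalgebra $P\le\prod_{i\in U}D_i$ that is maximal with $r\notin P$.
Let $\sigma_i$, for $i\in U$, be the congruences given by
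Proposition~\ref{prop:rect}.

A polynomial $f$ of $Q$ acts coordinatewise, by polynomials $f_v$ of the $D_v$.
Its constants are solutions, so this action preserves $P$ and every constraint
relation.

Fix distinct $x,y,z\in U$. Let $\sigma$ be the congruence of $Q$ that relates two
solutions if their values at $x$ are $\sigma_x$-related. We have $q^y_x=r_x$ and
$(q^x_x,r_x)\notin\sigma_x$, so $(q^x,q^y)\notin\sigma$. Let
$\delta\supseteq\sigma$ be a congruence that is maximal without this pair, and
let $\delta'$ be generated by $\delta$ and the pair. Then $\delta\prec\delta'$.
By (M1) there is a polynomial $f$, whose image is a minimal set $N$, with
$(fq^x,fq^y)\in\delta'\setminus\delta$. The tuples $fq^x|_U\in P$ and $f(r)$
agree outside $x$, and their values at $x$ are not $\sigma_x$-related. Hence
\[
f(r)\notin P.
\]
We contradict this in both alternatives of (M2).

Suppose (i) holds. Then $fq^x$ or $fq^y$ is the element $1$. Listing the
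coordinates $x,y,z$ first, write
\[
f(r)=(a,b,c,\vec e),\quad fq^x|_U=(a',b,c,\vec e),\quad
fq^y|_U=(a,b',c,\vec e),\quad fq^z|_U=(a,b,c',\vec e).
\]
The last three tuples are in $P$. If $fq^y=1$, then $fq^z=1$ too, since these
elements of $N$ agree at $x$ and so are $\delta$-related. Thus $b'=b$ and
$f(r)\in P$. If $fq^x=1$, the identities for $\wedge$ show that
$fq^y\wedge fq^z$ restricts to $(a,b',c',\vec e)$. This tuple is therefore in
$P$, and comparing it with $fq^y|_U$ gives $(c,c')\in\sigma_z$. Since
$(a,b,c',\vec e)\in P$, we again get $f(r)\in P$.

Suppose (ii) holds. Let $M$ be the trace that contains $fq^y$, and let $p$ be its
characteristic. Choose $\ell\in\{2,3\}$ different from $p$, and an
$\ell$-symmetric family $(H,(\alpha_W))$ through $r$. Note that $\alpha_i$ is
constant with value $r_i$ for each $i\in U$.

Let $v$ be any variable and let $h\in H$. By Definition~\ref{def:family} for the
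set $\{x,v\}$, some member of $G_{\{x,v\}}$ has the values $r_x$ at $x$ and
$\alpha_v(h)$ at $v$. By hypothesis it extends to some $q\in Q$. Now $q$ agrees
with $q^y$ at $x$, so $fq$ is $\delta$-related to $fq^y$, and $fq\in M$. This
shows that $f_v(\alpha_v(h))$ always lies in the projection $M_v$ of $M$.

Take $\mathrm{av}$ from Lemma~\ref{lem:average}. Each $\mathrm{av}_v$ is
idempotent and translation invariant on $M_v$. Define an assignment $q^*$ by
\[
q^*_v=\mathrm{av}_v\bigl((f_v(\alpha_v(h)))_{h\in H}\bigr).
\]
For a constraint $(W,R)$, translation invariance gives
$q^*|_W=\mathrm{av}((f(\alpha_W(h)))_{h\in H})$. This is a polynomial applied to
tuples from $G_W\subseteq R$, so it lies in $R$. Thus $q^*\in Q$. By idempotence
$q^*|_U=f(r)$, and so $f(r)\in P$.
\end{proof}

\begin{theorem}\label{thm:local}
Let $k\ge3$, and consider an instance over $\bT$ in which each constraint has at
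most $k-2$ variables. Suppose it has a reachable $k$-strategy with a
$2$-symmetric and a $3$-symmetric family through each of its members. Then every
member of the strategy extends to a solution.
\end{theorem}

\begin{proof}
We add the constraints one at a time, keeping the same strategy, and show that
every member extends to a solution in $\prod_vD_v$ of the constraints added so
far. This is trivial when there are none. Suppose it holds, and add $(W,R)$. Let
$r\in G_U$ with $|U|\le2$. Extend $r$ to a member of $G_{U\cup W}$, and extend
that to a solution of the earlier constraints. This solution satisfies the new
constraint, because $G_W\subseteq R$. Lemma~\ref{lem:key} now gives the claim for
all members of the strategy.
\end{proof}

The last step is what frees $k$ from the size of $\bT$. Adding a constraint seems
to cost $k-2$ levels of consistency, and Lemma~\ref{lem:key} restores them.

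\section{Fooling the quantifiers}\label{sec:fool}

Fix $k\ge1$, and put $n=10k$ and $\nu=n^2$. Let $\F$ be the smallest field whose
order is a power of $4$ and exceeds $\nu^2$. It contains an element $\omega$ of
multiplicative order $3$.

\subsection{The construction}

We call the elements of $[n]^2$ \emph{cells}, and its rows and columns
\emph{lines}. For each cell $c$ take a copy $V_c$ of $\F^n$. For a line $L$ let
$V_L=\bigoplus_{c\in L}V_c$, regarded as a subspace of $\bigoplus_cV_c$. It has
dimension $\nu$. Let $\Pi_L\colon V_L\to\F$ be the product of its $\nu$
coordinate functions.

For a subspace $U\le V_L$, let $Z(U)$ be the $\F$-span of the functions
$(x,y)\mapsto a(x)^2b(y)$ on $U\times U$, where $a$ is a linear form and $b$ is a
form of degree $\nu-2$. These spaces are compatible with restriction and with
linear substitutions. Part (a) of the next lemma is an easy case of the familiar
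test for low degree along lines.

\begin{lemma}\label{lem:poly}
(a) A function $\zeta\colon V_L\times V_L\to\F$ lies in $Z(V_L)$ if its
restriction to $U\times U$ lies in $Z(U)$ for every subspace $U$ of dimension at
most $3$.

(b) Let $g\in\GL(V_L)$ and $\lambda,\mu\in\F^*$. There is $\zeta\in Z(V_L)$ with
$\lambda\Pi_L(x)+\zeta(x,x)=\mu\Pi_L(gx)$ for all $x$ if, and only if,
$\lambda=\mu\det g$.
\end{lemma}

\begin{proof}
(a) Restricting to the span of $x,x',y$ gives
$\zeta(ux+x',y)=u^2\zeta(x,y)+\zeta(x',y)$ for $u\in\F$. Hence
$\zeta(x,y)=\sum_ix_i^2b_i(y)$, where $b_i(y)=\zeta(e_i,y)$ and $e_i$ is the
$i$th basis vector. The hypothesis also shows that $b_i$ has degree at most
$\nu-2$ on each affine line, and that $b_i(uy)=u^{\nu-2}b_i(y)$. By the first
property, $b_i$ is given by a polynomial of degree at most $\nu-2$ in each
variable. Its total degree is then less than $|\F|$, and by the second property
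it is homogeneous of degree $\nu-2$.

(b) Forms of degree $\nu<|\F|$ are determined by their values. The forms
$\zeta(x,x)$ make up the span of the monomials of degree $\nu$ that are divisible
by a square. These are all the monomials except $\Pi_L$. So $\zeta$ exists
exactly when the coefficients of $\Pi_L$ agree. In $\Pi_L(gx)$ this coefficient
is the permanent of $g$, which in characteristic $2$ is $\det g$.
\end{proof}

\begin{definition}
Let $\lambda$ assign an element $\lambda_L\in\F^*$ to each line $L$. The universe
of the structure $\mA_\lambda$ consists of the \emph{scalars} $u\in\F$, any
number of \emph{padding elements}, and the following elements \emph{on} each line
$L$:
\begin{itemize}
\item \emph{vectors} $(L,x)$, where $x\in V_L$;
\item \emph{points} $(L,x,y,a)$, where $x,y\in V_L$ and $a\in\F$;
\item \emph{sheets} $(L,U,z)$, where $U\le V_L$, $\dim U\le3$ and $z\in Z(U)$.
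\end{itemize}
There is a fixed linear preorder. Its classes are the single scalars, the single
padding elements, and for each line its vectors, its points and its sheets. Five
further relations consist, respectively, of all tuples of the forms
\begin{gather*}
\bigl(u,(L,x),(L,x'),(L,ux+x')\bigr),\qquad \bigl((L,x),(L',x)\bigr),\\
\bigl((L,x,y,a),(L,x),(L,y)\bigr),\qquad \bigl(u,(L,x,y,a),(L,x,y,a+u)\bigr),\\
\bigl((L,U,z),(L,x,y,z(x,y))\bigr)\quad\text{with }x,y\in U.
\end{gather*}
Finally, a unary relation \emph{marks} the points $(L,x,x,\lambda_L\Pi_L(x))$.
\end{definition}

The vocabulary does not depend on $k$, and only the marks depend on $\lambda$.
Let $\Gamma$ be the automorphism group of the reduct without the marks.

\begin{lemma}\label{lem:aut}
The elements of $\Gamma$ correspond to the pairs $(g,\zeta)$, where
$g=\bigoplus_cg_c$ with $g_c\in\GL(V_c)$, and $\zeta=(\zeta_L)_L$ with
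$\zeta_L\in Z(V_L)$. Such a pair fixes the scalars and the padding, and maps
\begin{gather*}
(L,x)\mapsto(L,gx),\qquad (L,x,y,a)\mapsto(L,gx,gy,a+\zeta_L(x,y)),\\
(L,U,z)\mapsto\bigl(L,gU,(z+\zeta_L)\circ(g^{-1}\times g^{-1})\bigr).
\end{gather*}
\end{lemma}

\begin{proof}
These maps preserve all the relations in question. Conversely, an automorphism
fixes each class of the preorder. By the first of the five relations it acts
linearly on each $V_L$. By the second, the maps on a row and a column preserve
their intersection $V_c$ and agree there. This gives $g$. The third and fourth
relations force the stated action on points, for some functions $\zeta_L$. By the
fifth, the action on points determines the action on sheets. The image of
$(L,U,0)$ is a sheet, so $\zeta_L$ restricts to a member of $Z(U)$ whenever
$\dim U\le3$. Lemma~\ref{lem:poly}(a) finishes the proof.
\end{proof}

Let $\mu_L=1$ for all lines. Let $\lambda_L=\omega$ for the first row, and
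$\lambda_L=1$ for all other lines. We put $\mA=\mA_\lambda$ and $\mB=\mA_\mu$,
with the same padding and hence the same universe $A$. In the proof of
Theorem~\ref{thm:main} we only use that $\lambda_L/\mu_L$ has order $3$ for one
line and is $1$ for the others. So the roles of $\mA$ and $\mB$ there can be
exchanged.

\subsection{Exact maps}

We say that $\gamma=(g,\zeta)\in\Gamma$ is \emph{exact at $L$} if it maps the
marked points of $\mA$ on $L$ onto those of $\mB$. This means that
\begin{equation}\label{eq:exact}
\lambda_L\Pi_L(x)+\zeta_L(x,x)=\mu_L\Pi_L(gx)\qquad\text{for all }x\in V_L.
\end{equation}
By Lemma~\ref{lem:poly}(b), for a given $g$ we can choose $\zeta_L$ to achieve
this if, and only if,
\begin{equation}\label{eq:det}
\prod_{c\in L}\det g_c=\lambda_L/\mu_L.
\end{equation}
A set $X\subseteq A$ \emph{meets} the lines on which its elements lie. We call
$\gamma$ \emph{exact on $X$} if it is exact at all these lines. In that case
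$\gamma|_X$ is a partial isomorphism from $\mA$ to $\mB$.

\begin{lemma}\label{lem:noniso}
The structures $\mA$ and $\mB$ are not isomorphic.
\end{lemma}

\begin{proof}
An isomorphism would be an element of $\Gamma$ that is exact at every line.
Multiplying~\eqref{eq:det} over the rows gives $\prod_c\det g_c=\omega$.
Multiplying over the columns gives $\prod_c\det g_c=1$.
\end{proof}

We use the following observation several times. Prescribe for each line a sum in
some abelian group, such that the rows and the columns have the same total. Let
$\cL$ be a set of fewer than $n$ lines.
\begin{itemize}
\item[(G)] Any assignment to the cells of the lines in $\cL$ that has the
prescribed sums on these lines extends to an assignment with the prescribed sums
on all lines.
\end{itemize}
Indeed, the other cells form a non-empty subgrid, whose outstanding row sums and
column sums have the same total. These sums can be met using one row and one
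column of the subgrid.

\begin{lemma}\label{lem:extend}
Let $\gamma$ be exact at all lines in a set $\cL$ of fewer than $n$ lines.

(a) For each $L_0\notin\cL$, some $(g,\zeta)\in\Gamma$ agrees with $\gamma$ on
all elements on the lines in $\cL$ and is exact at every line except $L_0$.
Moreover, $\prod_{c\in L_0}\det g_c$ differs from $\lambda_{L_0}/\mu_{L_0}$ by a
power of $\omega$.

(b) If $\gamma'$ is also exact at all lines in $\cL$, there is an automorphism
$\beta$ of $\mB$ such that $\beta\gamma$ and $\gamma'$ agree on all elements on
these lines.
\end{lemma}

\begin{proof}
(a) Apply (G) to the determinants, in the group $\F^*$. Prescribe the products
in~\eqref{eq:det}, changing the one at $L_0$ by a power of $\omega$ so that the
totals agree. Keep $g_c$ and $\zeta_L$ as in $\gamma$ on the lines in $\cL$.
Choose the other $g_c$ with the determinants found, and the other $\zeta_L$ by
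Lemma~\ref{lem:poly}(b).

(b) The map $\gamma'\gamma^{-1}$ preserves the marks of $\mB$ on the lines in
$\cL$, so its determinant on each of them is $1$. Extend it as in (a), with all
prescribed products equal to $1$.
\end{proof}

In particular, if $\gamma$ is exact on $X$ and $|X\cup Y|<n$, then some $\gamma'$
is exact on $X\cup Y$ and agrees with $\gamma$ on $X$.

\subsection{Two symmetric families}

The mismatch between $\mA$ and $\mB$ can be seen in two ways. It is an unsolvable
system of equations modulo $3$ on the determinants. It is also an unsolvable
system in characteristic $2$ on the function $\zeta_{L_0}$ of a single line. Each
view gives one family.

\begin{proposition}\label{prop:families}
Let $\gamma_0$ be exact on a set $X_0$ with $|X_0|\le4k$, and let
$\ell\in\{2,3\}$. There are a finite abelian $\ell$-group $H$ and elements
$\gamma_{X,h}\in\Gamma$, for $X\subseteq A$ with $|X|\le3k$ and $h\in H$, such
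that
\begin{itemize}
\item $\gamma_{X,h}$ is exact on $X_0\cup X$ and agrees with $\gamma_0$ on $X_0$,
and
\item for all $Y\subseteq X$ there is $s\in H$ such that $\gamma_{X,h}$ and
$\gamma_{Y,h+s}$ agree on $Y$ for every $h\in H$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\cL_0$ be the set of lines met by $X_0$, and choose $L_0\notin\cL_0$. By
Lemma~\ref{lem:extend}(a) we may assume that $\gamma_0=(g,\zeta)$ is exact at
every line except $L_0$, and that
$\omega^\epsilon\prod_{c\in L_0}\det g_c=\lambda_{L_0}/\mu_{L_0}$. For each $X$,
the lines met by $X_0\cup X$, together with $L_0$, number at most $7k+1<n$.

\emph{The case $\ell=3$.} Consider the maps $s$ from the cells to $\Z/3\Z$ that
vanish on the lines in $\cL_0$. Let $H$ be the group of those whose sum along
every line is zero. Say that $s$ \emph{fits} $L$ if its sum along $L$ is
$\epsilon$ when $L=L_0$, and is zero otherwise. Define $\gamma_s=(g^s,\zeta^s)$
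by
\[
g^s_c=g_c\circ\mathrm{diag}(\omega^{s(c)},1,\dots,1),
\]
with $\zeta^s_L$ chosen as a function of $s|_L$ alone. We take
$\zeta^s_L=\zeta_L$ for $L\in\cL_0$, and by~\eqref{eq:det} we can make $\gamma_s$
exact at every line that $s$ fits. The action of $\gamma_s$ on the elements on
$L$ then depends only on $s|_L$.

By (G), for each $X$ there is $s_X$ that vanishes on $\cL_0$ and fits all lines
met by $X$. Here we balance the totals on some line that is not involved. Put
$\gamma_{X,h}=\gamma_{s_X+h}$. The first condition holds. If $Y\subseteq X$, then
$s_X-s_Y$ vanishes on $\cL_0$ and has sum zero along the lines met by $Y$. By (G)
it agrees on all these lines with some $s\in H$, and this gives the second
condition.

\emph{The case $\ell=2$.} Let
$H=\{\eta\in Z(V_{L_0})\mid\eta(x,x)=0\text{ for all }x\}$, under addition. The
\emph{support} of a vector, point or sheet is the subspace $\langle x\rangle$,
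$\langle x,y\rangle$ or $U$, respectively. The image of an element on $L$ with
support $U$ depends only on the restrictions of $g$ to $U$ and of $\zeta_L$ to
$U\times U$.

Let $U_X\le V_{L_0}$ be the sum of the supports of the elements of $X$ on $L_0$.
Its dimension is at most $9k<n$. Choose a cell $c\in L_0$ whose other line is not
met by $X_0\cup X$. The projection of $U_X$ to $V_c$ is a proper subspace. We can
therefore give $g_c$ any non-zero determinant without changing it on that
projection. This yields $g^X$ that differs from $g$ only on $V_c$, agrees with
$g$ on $U_X$, and satisfies~\eqref{eq:det} at $L_0$. Choose
$\zeta^X\in Z(V_{L_0})$ satisfying~\eqref{eq:exact} at $L_0$ for $g^X$. Let
$\gamma_{X,h}$ consist of $g^X$, the function $\zeta^X+h$ at $L_0$, and the
functions $\zeta_L$ at the other lines. It is exact at $L_0$, and it agrees with
$\gamma_0$ on all other lines met by $X_0\cup X$. So the first condition holds.

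Let $Y\subseteq X$. Both $g^X$ and $g^Y$ agree with $g$ on $U_Y$.
By~\eqref{eq:exact}, the function $\eta=\zeta^X-\zeta^Y$ then satisfies
$\eta(x,x)=0$ for $x\in U_Y$. Take a linear projection $\rho$ of $V_{L_0}$ onto
$U_Y$, and put $s(x,y)=\eta(\rho x,\rho y)$. Then $s\in H$, and $\zeta^X+h$
agrees with $\zeta^Y+h+s$ on $U_Y\times U_Y$. This gives the second condition.
\end{proof}

\subsection{Inexpressibility}

\begin{theorem}\label{thm:main}
For every $k$, and with any amount of padding, the non-isomorphic structures
$\mA$ and $\mB$ satisfy the same sentences of $\LT{k}$.
\end{theorem}

\begin{proof}
We prove by induction on $\varphi\in\LT{k}$ that
\[
\mA\models\varphi(\vec a)\iff\mB\models\varphi(\gamma_0\vec a)
\]
whenever $\vec a$ has at most $k$ entries and $\gamma_0\in\Gamma$ is exact on
$\vec a$. The atomic and Boolean cases are immediate.

Consider a counting quantifier over $m$-tuples. Partition $A^m$ according to the
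classes of the preorder to which the entries belong. Each part is invariant under
$\Gamma$. By Lemma~\ref{lem:extend}, for each part there is a map that agrees
with $\gamma_0$ on $\vec a$, and is exact on $\vec a$ and on every tuple in the
part. These maps combine to a bijection of $A^m$. By induction it preserves the
truth of the quantified formula, so the two counts are equal.

Now let $\varphi=Q_{\CSP(\mC)}\,\cI$, where $\cI$ has dimension $m$. Put
$\mX=\cI(\mA,\vec a)$ and $\mY=\cI(\mB,\gamma_0\vec a)$. By symmetry it suffices
to assume $\mY\to\mC$ and prove $\mX\to\mC$. We may take $\mC$ to be a core, with
$\bT$ as in Section~\ref{sec:taylor}. Let $j$ be the largest arity in its
vocabulary, so that $mj\le k$.

The homomorphisms $\mY\to\mC$ form a subalgebra of $\bT^{A^m}$. The group
$\Delta$ of automorphisms of $\mB$ that fix $\gamma_0\vec a$ acts on this algebra
by $q\mapsto q\circ\beta$. Let $Q_0$ be a minimal $\Delta$-invariant subalgebra,
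and let $q$ be a reachable element of $Q_0$. By minimality, $Q_0$ is generated by
$\{q\circ\beta\mid\beta\in\Delta\}$.

View $\mX$ as an instance over $\bT$ with set of variables $A^m$. For a set $W$
of at most $j+2$ variables, let $\hat W\subseteq A$ be the set of their entries.
Then $|\hat W|\le3k$. Let $E(W)$ be the set of those $\gamma\in\Gamma$ that are
exact on $\vec a$ and on $\hat W$, and agree with $\gamma_0$ on $\vec a$. Define
\[
G_W=\{(q\circ\gamma)|_W\mid\gamma\in E(W)\}.
\]
By Lemma~\ref{lem:extend}(a), these sets are non-empty and the restriction maps
between them are onto. If variables in $W$ form a tuple in a relation of $\mX$,
then by induction every $\gamma\in E(W)$ maps this tuple into the corresponding
relation of $\mY$. So $q\circ\gamma$ satisfies the constraint, and $(G_W)$ is a
$(j+2)$-strategy.

The strategy is reachable. For a variable $v$, the set
$O=\{\gamma v\mid\gamma\in E(v)\}$ is an orbit of $\Delta$, by
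Lemma~\ref{lem:extend}(b), and $G_v=q(O)$. For any $w\in O$, evaluation at $w$
maps the generators of $Q_0$ onto $G_v$. It therefore maps $Q_0$ onto $D_v$, and
$q(w)$ is reachable in $D_v$ by Lemma~\ref{lem:image}.

Finally, let $r=(q\circ\gamma)|_U$ with $\gamma\in E(U)$, and let
$\ell\in\{2,3\}$. Apply Proposition~\ref{prop:families} to $\gamma$, with $X_0$
consisting of $\hat U$ and the entries of $\vec a$. The maps
$\alpha_W(h)=(q\circ\gamma_{\hat W,h})|_W$ form an $\ell$-symmetric family
through $r$. By Theorem~\ref{thm:local}, $\mX\to\mC$.
\end{proof}

To pass from isomorphism to hard CSP we use the standard reduction through minors
of polymorphisms~\cite{BBKO21}. For $f\colon\mC^I\to\mC$ and $\pi\colon I\to J$,
the minor $f^\pi\colon\mC^J\to\mC$ is given by $f^\pi(u)=f(u\circ\pi)$. If $\mC$
is not a Taylor template, there is a map $\xi$ that assigns to each polymorphism
$f\colon\mC^I\to\mC$ an element of $I$, such that
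$\xi(f^\pi)=\pi(\xi(f))$~\cite{MM08,BOP18}.

\begin{theorem}\label{thm:dichotomy}
For a finite structure $\mC$, the class $\CSP(\mC)$ is definable in $\LT{\omega}$
if, and only if, $\mC$ is a Taylor template.
\end{theorem}

\begin{proof}
One direction is trivial. Suppose that $\mC$ is not a Taylor template. Take $\mA$
and $\mB$ without padding, and let $\mX$ be either of them. For $\vec a\in A^4$,
let $\Lambda(\vec a)$ be the set of $4$-tuples whose atomic type in $\mA$ equals
that of $\vec a$ in $\mX$. It is non-empty by Lemma~\ref{lem:extend}. Let
$\pi_i\colon\Lambda(\vec a)\to A$ be the $i$th projection.

Form the disjoint union of a copy $\{a\}\times\mC^A$ for each $a\in A$ and a copy
$\{\vec a\}\times\mC^{\Lambda(\vec a)}$ for each $\vec a\in A^4$. Let $\sim$ be
the equivalence relation generated by $(a_i,u)\sim(\vec a,u\circ\pi_i)$. Close
all relations under $\sim$, and call the result $\mX^*$. It is homomorphically
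equivalent to its quotient by $\sim$. So $\mX^*\to\mC$ if, and only if, there are
polymorphisms $f_a$ and $f_{\vec a}$ with $f_{a_i}=f_{\vec a}^{\pi_i}$ for all
$\vec a$ and $i$. If $\mX=\mA$, the projections onto the coordinates $a$ and
$\vec a$ will do. Conversely, given such polymorphisms, the map
$a\mapsto\xi(f_a)$ sends each $\vec a$ into $\Lambda(\vec a)$. All our relations
have arity at most $4$, so this map is an isomorphism from $\mX$ to $\mA$. Hence
$\mA^*\in\CSP(\mC)$ and $\mB^*\notin\CSP(\mC)$.

Now add one padding element for each function $u$ from $A$, or from a subset of
$A^4$, to $C$. Every padding element is definable with two variables, by its
position in the preorder. Code the elements $(a,u)$ and $(\vec a,u)$ as
$5$-tuples. The universe of $\mX^*$, its relations before closure, and the pairs
that generate $\sim$ are defined by infinitary Boolean combinations of atomic
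formulas and of these definitions. The same formulas serve for $\mA$ and $\mB$.
Closing under $\sim$ takes a bounded number of further variables. We obtain a
$5$-dimensional interpretation whose number $c$ of variables depends only on
$\mC$. If a sentence of $\LT{k_0}$ defined $\CSP(\mC)$, its translation would
distinguish the padded structures for $k=5k_0+c$. This contradicts
Theorem~\ref{thm:main}.
\end{proof}

\begin{theorem}\label{thm:ptime}
There is a class of structures in $\PTIME$ that is not definable in
$\LT{\omega}$.
\end{theorem}

\begin{proof}
Let $\cK$ consist of the structures isomorphic to $\mA$, for some $k$ and some
amount of padding. The preorder determines both of these. So $\cK$ contains none
of the structures $\mB$, and by Theorem~\ref{thm:main} it is not definable.

To decide $\cK$, read $k$ and the padding from the preorder of the input $\mD$,
and check the sizes of the classes. An isomorphism $\mA\to\mD$ is forced on the
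scalars and the padding. On the vectors it is determined by the images of the
$n^3$ basis vectors of the spaces $V_c$. The image of a basis vector of $V_c$
must be one of the $|\F|^n$ vectors shared by the two lines through $c$. This
leaves at most $|\F|^{\nu^2}$ candidates. We can try them all, since there are
already $|\F|^{3\binom{\nu}{2}}\ge|\F|^{\nu^2}$ sheets over a single subspace of
dimension $3$.

Fix a candidate that is an isomorphism on scalars and vectors. The points of
$\mD$ over each pair $(x,y)$ must carry a regular action of $\F$ by the fourth
relation. Choose an origin among them, and so identify them with $\F$. The sheets
of $\mD$ on $L$ must then be, for each $U$, the graphs of the members of a coset
$z_{L,U}+Z(U)$. Its marked points must be the graph of a function $c_L$ on the
diagonal. If these checks succeed and $\mD$ has no further tuples, the candidate
extends to an isomorphism exactly when there are functions $\zeta_L$ with
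\[
\zeta_L|_{U\times U}\in z_{L,U}+Z(U)\quad\text{for all }U,\qquad
\lambda_L\Pi_L(x)+\zeta_L(x,x)=c_L(x)\quad\text{for all }x.
\]
This is a linear system of polynomial size over $\F$.
\end{proof}

\begin{corollary}\label{cor:fpc}
Fixed-point logic with counting, extended by the vectorized quantifiers for the
uniform Siggers and Maltsev CSP over all vocabularies, does not define every
property in $\PTIME$.
\end{corollary}

\begin{proof}
Pad $\mA$ and $\mB$ so that at least half of their elements are padding. The
number sort can then be coded by tuples of padding elements. By
Proposition~\ref{prop:uniform} and closure under interpretations, the added
quantifiers are expressible in $\LT{\omega}$. Unfolding fixed points in the usual
way~\cite{Otto97}, each sentence is equivalent on such structures to a sentence
of $\LT{k}$, for some $k$. So it does not define the class $\cK$ of
Theorem~\ref{thm:ptime}.
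\end{proof}

\section{Conclusion}

The line drawn by the CSP dichotomy is also a line of definability. Counting,
infinitary connectives, interpretations and oracles for all Taylor templates
together define no problem on its hard side, and they do not exhaust $\PTIME$.
The algebraic reason is Theorem~\ref{thm:local}. Although a Taylor algebra may
involve many primes, each obstruction that survives local consistency is confined
to one of them. That theorem does not refer to our particular structures, and it
can be applied to any construction that supplies the two symmetric families.

Our results concern quantifiers given by total polymorphisms. They make no claim
about the unvectorized families of Dawar and Hella, which also contain
NP-complete problems. Two further questions seem worth pursuing. The unpadded
structures have $2^{O(k^4\log k)}$ elements, and it would be interesting to know
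whether polynomial size is possible. One may also ask for a similar theorem for
quantifiers given by tractable promise CSP, where polymorphisms cannot be
composed and minimal sets are not available.

\end{document}
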